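\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bV}{{\mathbb V}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sW}{{\mathcal W}}
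\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fl}{{\mathrm{fl}}}
\newcommand{\bs}{{\mathbf s}}

\begin{document}

\begin{abstract}
Parshall and Scott constructed semisimple series, with Kazhdan--Lusztig multiplicities, for quantum Weyl modules in types $A$ and $D$. We determine the radical series of every quantum Weyl module, in every type and at every complex root of unity $\zeta$. The result follows from an equivalence of highest weight categories between each linkage class of the quantum group and a parabolic block of an affine Lie algebra at negative level. This equivalence is proved with no condition on $\zeta$, and without the Kazhdan--Lusztig tensor structure. The main step shows that a linkage class does not change when the $\rho$-shifted weights and the order of $\zeta$ are multiplied by the same integer prime to $6$. As applications, Lusztig's character formula and Soergel's tilting character formula hold at all roots of unity.
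\end{abstract}

\title[The radical series of a quantum Weyl module]{The radical series of a quantum Weyl module at an arbitrary root of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $U_\zeta$ be the Lusztig quantum enveloping algebra of a complex simple Lie algebra $\fg$ at a root of unity $\zeta$. Its Weyl modules have classical characters but are seldom irreducible, and a basic problem is to find their radical series. Parshall and Scott \cite{PS0} solved it for regular highest weights, when the order $e$ of $\zeta^2$ is odd and exceeds the Coxeter number (with some further mild conditions). In \cite{PS} they turned to small and even $e$. In types $A$ and $D$, with $e\geq3$ in type $D_{2n+1}$, they constructed a series with semisimple sections in every Weyl module, and expressed its multiplicities by inverse Kazhdan--Lusztig polynomials. They left open whether this is the radical series for singular weights, and what happens in the other types.

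Shan, Varagnolo and Vasserot \cite{SVV} proved that singular parabolic blocks for affine Lie algebras are standard Koszul, and Ko \cite{Ko} used this to compute $\Ext$-groups in singular quantum blocks. Their results answer the first question whenever the Kazhdan--Lusztig functor \cite{KL}, \cite{L2} is an equivalence. Outside types $A$ and $D$, this is known when the order of $\zeta$ is at least $14$, $20$, $32$ in types $E_6$, $E_7$, $E_8$, and above an unspecified bound in the non-simply laced types; see \cite{T} and \cite[\S2.2]{Ko}. (The non-simply laced case is treated as a hypothesis in \cite[Rem. 11.15]{KZ}.) The approach of \cite{ABG} requires regular weights. As far as we know, even the irreducible characters were not known in general for small orders.

This paper removes all of these restrictions. Let $\fg$ and $\zeta$ be arbitrary. We prove that each linkage class of finite dimensional $U_\zeta$-modules is equivalent to a parabolic block for an affine Lie algebra (Theorem \ref{equiv}). It follows that the Kazhdan--Lusztig correspondence holds, as an equivalence of highest weight categories, at every negative rational level (Corollary \ref{KLcor}). It also follows that, for all linked $x$ and $y$, regular or not,
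$$\sum_{i\geq0}[\rad^i\Delta(x)/\rad^{i+1}\Delta(x):L(y)]\,t^i=t^{l(w_x)-l(w_y)}\,\overline Q_{w_y,w_x}$$
(Theorem \ref{main}; the notation is explained in \S2). We do not show that our equivalences are monoidal.

At a small order there are no regular weights to translate from. We get around this with Theorem \ref{dilation}, which identifies a linkage class for $\zeta$ with a singular linkage class for a root of unity of much larger order. (In type $A$, comparisons of decomposition numbers at different orders go back to James and Mathas \cite{JM}.) The proof takes up \S\S3--6. We embed the finite dimensional modules in a deformed category $\sO$ for the mixed quantum group of \cite{Ga}. We describe that category by lattices which depend only on an arrangement of hyperplanes, and then recognize the dual Weyl modules inside it. Large orders are treated in \S7.

The closest earlier work is that of Losev \cite{Lo}. For $\zeta$ of odd order (prime to $3$ in type $G_2$), he describes the mixed category $\sO$ using the same deformation and a functor of Whittaker coinvariants, which he proves to be fully faithful on modules with Verma flags. We take this strategy from him. Localization in codimension one comes from \cite{AJS}, and lattices with flags from Fiebig \cite{F1}, \cite{F2}. The passage to tilting modules in \S7 is in the spirit of \cite{RW} and \cite{BR}; see also \cite{Vu}. The new ingredients are a proof of faithfulness valid at every root of unity (Proposition \ref{key}), and the recovery of the finite dimensional modules from the mixed category (Lemma \ref{recognize} and \S6).

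\section{Notation}

\noindent\underline{Finite notation:}
\begin{enumerate}
\item $\Phi\supset\Phi^+\supset\{\alpha_1,\dots,\alpha_r\}$: roots, positive roots and simple roots of $\fg$. The Weyl group is $W$, with longest element $w_0$. Short roots satisfy $(\alpha,\alpha)=2$, and $d_\alpha=(\alpha,\alpha)/2$. Put $d=\max d_\alpha$.
\item $X\supset X^{++}$: the weight lattice and the strictly dominant weights. \emph{A module of highest weight $\lambda$ is always labeled by $x=\lambda+\rho$}, so no dot action on $X$ is needed.
\item $\hgt:X\to\mathbb R$: a fixed injective additive map with $\hgt\alpha_i>0$ for all $i$.
\end{enumerate}

\noindent\underline{Affine notation:}
\begin{enumerate}
\item $\ell_\alpha$: the order of $\zeta^{2d_\alpha}$. A \emph{hyperplane} is a set $H=H_{\alpha,n}=\{x\,|\,\langle x,\alpha^\vee\rangle=n\}$ with $\alpha\in\Phi^+$ and $n\in\ell_\alpha\bZ$. The reflections $s_H$ generate a group $W_\zeta$. It is a Coxeter group, with length function $l$, on the set $S$ of reflections in the walls of the alcove $C=\{x\,|\,0<\langle x,\alpha^\vee\rangle<\ell_\alpha\text{ for all }\alpha\in\Phi^+\}$.
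\item A \emph{linkage class} is an orbit $\Omega=W_\zeta b$, with $b\in\overline C\cap X$. The stabilizer of $b$ is $W_J$, for some $J\subsetneq S$. Put $\Omega^+=\Omega\cap X^{++}$. For $x\in\Omega^+$, $w_x$ is the shortest element with $w_0w_xb=x$. We order $\Omega^+$ by the Bruhat order on the $w_x$.
\item $P_{y,w}\in\bZ[t^2]$: the Kazhdan--Lusztig polynomials of $W_\zeta$. A bar replaces $t$ by $t^{-1}$. Let $\sW$ be the set of $w$ which are longest in $Ww$. For $y,w\in\sW$, define $Q_{y,w}$ by
$$\sum_{z\in\sW}(-1)^{l(z)-l(y)}P_{y,z}Q_{z,w}=\delta_{y,w}.$$
\item The set $\{\ell_\alpha\alpha\}$ is a root system similar to $\Phi$ or $\Phi^\vee$. So $(W_\zeta,S)$ is the Weyl group of an untwisted affine Lie algebra $\fa$, and $W$ belongs to a maximal parabolic subalgebra $\fp$. Define weights $\lambda_J^\pm$ of $\fa$ by $\lambda^\pm_J+\rho_\fa=\pm\sum_{s\notin J}\Lambda_s$, where the $\Lambda_s$ are the fundamental weights.
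\item $\sO_J^+$: the block of $\lambda_J^+$ in the category $\sO$ of $\fa$. We label the weight $w\cdot\lambda^+_J$ by $wb\in\Omega$. It is $\fp$-dominant if and only if $wb\in\Omega^+$.
\item $\sO^\fp_J$: the finite length modules in category $\sO$ whose composition factors have highest weights $w_x\cdot\lambda_J^-$, $x\in\Omega^+$. This is a parabolic block at negative level, and its standard objects are parabolic Verma modules.
\end{enumerate}

\noindent\underline{Quantum notation:}
\begin{enumerate}
\item $O=\bC[[\hbar]]$, $\bK=\bC((\hbar))$, $q=\zeta e^\hbar$, $q_i=q^{d_{\alpha_i}}$.
\item $U_\bK$: the quantum enveloping algebra, with the conventions of \cite{Ja}. In particular, the coproduct of $F_i$ is $F_i\otimes K_i^{-1}+1\otimes F_i$. Its Lusztig form is $U_O$, with subalgebras $U_O^\pm$.
\item $\sC_O$: the $X$-graded $U_O$-modules of type 1 which are finitely generated over $O$. Those killed by $\hbar$ form the category $\sC_\zeta$ of finite dimensional $U_\zeta$-modules. Its objects with all composition factors labeled by $\Omega^+$ form $\sC_\zeta[\Omega]$.
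\item $\Delta(x)$, $\nabla(x)$, $L(x)$, $T(x)$, for $x\in X^{++}$: the Weyl, dual Weyl, irreducible and indecomposable tilting modules. The character of $\Delta(x)$ is the Weyl character $\chi(x)$.
\end{enumerate}

The following facts hold for every $\zeta$; see \cite{An}, \cite[Chs. 27, 29]{L1}, \cite{Pa}. The category $\sC_\zeta$ is a highest weight category with a duality. The modules $\Delta(x)$, $\nabla(x)$, $T(x)$ lift to $O$-free modules $\Delta_O(x)$, $\nabla_O(x)$, $T_O(x)$. Tensor products of tilting modules are tilting, and $\Hom$ between tilting modules commutes with reduction modulo $\hbar$. We also use \cite[31.2.7]{L1}:
\begin{equation}\label{dominant}
\begin{minipage}{0.85\textwidth}
in an integrable module over any base ring, a nonzero weight vector killed by all $E_i^{(n)}$, $n>0$, has dominant weight. If its weight is $0$, it is also killed by all $F_i^{(n)}$, $n>0$.
\end{minipage}
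\end{equation}

\section{Module categories}

Let $(\ ,\ )$ be the Hopf pairing of $U_\bK^-$ with $U^+_\bK$. Define operators on $U_\bK^-$ by $(\partial_ia,u)=(a,E_iu)$ and $(\partial_i'a,u)=(a,uE_i)$. If $a$ has weight $-\beta$, then \cite[6.15, 6.17]{Ja} give
\begin{equation}\label{comm}
E_ia-aE_i=\partial_i'(a)K_i^{-1}-K_i\partial_i(a),\qquad \partial_i(aa')=\partial_i(a)a'+q^{(\alpha_i,\beta)}a\,\partial_i(a').
\end{equation}
Put $A=\{a\in U^-_\bK\,|\,(a,U_O^+)\subseteq O\}$. This is an $O$-algebra containing $f_i=(q_i-q_i^{-1})F_i$. The orthogonality of PBW bases \cite[8.29]{Ja} shows that $A\subseteq U_O^-$. By the commutation rule in a Drinfeld double,
$$U^{\rm mix}=A\otimes O[K_1^{\pm1},\dots,K_r^{\pm1}]\otimes U_O^+$$
is a subalgebra of $U_O$, and it is stable under the coproduct.

Let $R=O[[v_0,v_1,\dots,v_r]]$, with fraction field $\bF$. Put $v_\beta=\sum n_iv_i$ for $\beta=\sum n_i\alpha_i$. (The variable $v_0$ is idle until \S7.) For $H=H_{\alpha,n}$ put
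$$h_H=v_\alpha+d_\alpha n\hbar .$$
These linear forms are pairwise non-proportional. We regard $O$, $\bK$ and $\bC$ as $R$-algebras by sending each $v_i$ to $0$.

Let $\sM_{\leq n}$ be the category of $X$-graded $R\otimes_OU^{\rm mix}$-modules such that $K_i$ acts on the $\mu$-weight space by $q^{(\mu,\alpha_i)}e^{v_i}$, and all weights $\mu$ satisfy $\hgt(\mu+\rho)\leq n$. Put $\sM=\bigcup_n\sM_{\leq n}$. The objects killed by all the $v_i$ form $\sM_O$. A weight vector killed by all $E_i^{(n)}$, $n>0$, is called \emph{singular}. Every nonzero object contains a nonzero singular vector.

For $x\in X$, let $M(x)$ be the Verma module of highest weight $x-\rho$. It is free over $R\otimes_OA$ on a highest weight vector $\xi$. Let $\sM^\fl$ consist of the modules with a finite Verma flag. Since $\Ext^1(M(y),M(x))=0$ unless $x>y$, a flag can be arranged so that $\hgt$ decreases from submodule to quotient. If $V\in\sC_O$ is $O$-free, then $V\otimes M(x)$ has a flag with sections $M(x+\mu)$, where $\mu$ runs over the weights of $V$.

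\begin{lem}\label{recognize}
(a) Restriction makes $\sC_O$ a full abelian subcategory of $\sM_O$.

(b) If $0\to V'\to V\to V''\to0$ is exact in $\sM_O$, and $V',V''\in\sC_O$ are $O$-free, then $V\in\sC_O$.

(c) Let $x\in X^{++}$. Up to isomorphism, $\nabla_O(x)$ is the only $V\in\sM_O$ such that
\begin{enumerate}
\item[(i)] $\hbar$ is injective on $V$, and $V\otimes_O\bK$ is an irreducible quotient of $M(x)\otimes_R\bK$;
\item[(ii)] $\Hom(M(x),V)\cong O$, and $\Hom(M(y),V/\hbar V)=0$ for $y\neq x$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) A morphism $V\to V'$ in $\sM_O$ is a singular vector of weight $0$ in the integrable module $\Hom_O(V,V')$. By \eqref{dominant} it is $U_O$-linear.

(b) The sequence splits over $\bK$. Hence $V$ is the set of pairs $(v',v'')\in(V'\otimes\bK)\oplus V''$ such that $v'$ represents $\varphi(v'')$, for a morphism $\varphi:V''\to V'\otimes\bK/O$ in $\sM_O$. As in (a), $\varphi$ is $U_O$-linear. So $V$ is stable under $U_O$.

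(c) The module $\nabla_O(x)$ is dual to $\Delta_O(x)=U_O^-\xi$. It therefore satisfies (i) and (ii), and it is the largest graded $U_O^+$-stable $O$-submodule of $\nabla_O(x)\otimes\bK$ with top weight space $O\xi$. So any $V$ satisfying (i) and (ii) embeds in $\nabla_O(x)$, with the same rank and the same top weight space. By (ii), the kernel of $V/\hbar V\to\nabla(x)$ contains no nonzero singular vector, and so is zero. Now Nakayama's lemma gives $V=\nabla_O(x)$.
\end{proof}

We next define the functor of Whittaker coinvariants, using a homomorphism of Feigin (see \cite{IM}). For $\beta=\sum n_i\alpha_i$ with all $n_i\geq0$, put
$$E_\beta=E_1^{(n_1)}\cdots E_r^{(n_r)},\qquad \psi(a)=(a,E_\beta)\quad(a\in A_{-\beta}).$$
The coproduct of $E_{\beta+\beta'}$ has a single term of bidegree $(\beta,\beta')$. It gives
\begin{equation}\label{mult}
\psi(aa')=q^{\epsilon(\beta,\beta')}\psi(a)\psi(a')\qquad(a\in A_{-\beta},\ a'\in A_{-\beta'})
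\end{equation}
for an integral bilinear form $\epsilon$ on $\bZ\Phi$. In particular, $\psi(f_i^n)$ is a unit. Let $\bT$ be the $O$-algebra with basis $z^\beta$ of weight $-\beta$ ($\beta\in\bZ\Phi$), and product $z^\beta z^{\beta'}=q^{\epsilon(\beta,\beta')}z^{\beta+\beta'}$. Then $a\mapsto\psi(a)z^\beta$ is a graded homomorphism $A\to\bT$. Fix a set $X_0$ of representatives for $X/\bZ\Phi$, and put
$$\bV N=\bigoplus_{\mu\in X_0}(\bT\otimes_AN)_\mu\qquad(N\in\sM).$$
Multiplying by a suitable $z^\beta$, each weight vector of $N$ has a class in $\bV N$. The functor $\bV$ commutes with $\otimes_RD$ for any $R$-module $D$, and $\bV M(x)=R$. It is exact on short exact sequences whose last term has a Verma flag, since these split over $R\otimes_OA$.

\section{Singular vectors and linkage}

Fix $x\in X$, $\beta\in\mathbb N\Phi^+$ and an $R$-module $D$. The $(x-\rho-\beta)$-weight space of $M(x)\otimes_RD$ is $A_{-\beta}\otimes_OD=\Hom_O(U^+_{O,\beta},D)$. For $\gamma\in\bZ\Phi$ put $\tau(\gamma)=q^{(\gamma,2x-\beta)}e^{2v_\gamma}$.

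\begin{lem}\label{trace}
A vector $a\in A_{-\beta}\otimes D$ is singular if and only if $(a,u'u)=\tau(\gamma)(a,uu')$ for all $\gamma$ and all $u\in U^+_{O,\gamma}$, $u'\in U^+_{O,\beta-\gamma}$.
\end{lem}

\begin{proof}
Write $E=E_i$ and $\tau=\tau(\alpha_i)$, and let $k$ be the eigenvalue of $K_i$ on $\xi$. By \eqref{comm}, the action of $E$ on $M(x)$ satisfies $(E\cdot a,u)=k^{-1}(a,uE-\tau Eu)$. Replacing $\beta$ by $\beta-\alpha_i$ multiplies $\tau$ by $q_i^2$. So the $q$-binomial theorem gives
$$(E^{(n)}\cdot a,u)=k^{-n}\sum_{j=0}^n(-\tau)^jq_i^{j(n-1)}(a,E^{(j)}uE^{(n-j)}).$$
This formula holds over $R$, hence for all $D$. Suppose that the identity in the lemma holds for $E^{(j)}$, $j<n$. Since $\sum_j(-1)^jq_i^{j(n-1)}\left[{n\atop j}\right]_{q_i}=0$, the right side is then a unit times $\tau^n(a,E^{(n)}u)-(a,uE^{(n)})$. By induction, $a$ is singular exactly when the identity holds for all $E_i^{(n)}$. These elements generate $U_O^+$.
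\end{proof}

The induction in the next proof is an integral version of the classical construction of singular vectors by simple reflections \cite{MFF}.

\begin{prop}\label{key}
If $a\in A_{-\beta}\otimes\bC$ is a nonzero singular vector of $M(x)\otimes_R\bC$, then $\psi(a)\neq0$.
\end{prop}

\begin{proof}
We use induction on the sum of the coefficients of $\beta$, for all $x$ at once. The case $\beta=0$ is clear. Otherwise, choose $i$ with $\langle\beta,\alpha_i^\vee\rangle>0$, and drop the subscript $i$ from $E,f,K,\partial,\alpha$. Adding $\ell_\alpha$ times the $i$th fundamental weight to $x$ does not change $\tau$ modulo the maximal ideal. So, by Lemma \ref{trace}, we may assume that $n:=\langle x,\alpha^\vee\rangle$ satisfies $1\leq n\leq\ell_\alpha$.

Let $A'=A\cap\ker\partial$. The operators $\partial^{(j)}=\partial^j/[j]!$ preserve $A$. If $a'\in A'$ is homogeneous, then by \eqref{comm} $\partial^{(j)}$ sends both $a'f^j$ and $f^ja'$ to unit multiples of $a'$. Induction on the largest $j$ with $\partial^{(j)}a\neq0$ now gives
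$$A=\bigoplus_{j\geq0}A'f^j=\bigoplus_{j\geq0}f^jA'.$$
Thus left and right multiplication by $f$ are injective on $A\otimes\bC$. Also $f^n\xi$ is singular in $M(x)\otimes_RO$, and it generates a copy $Af^n\xi$ of $M(x-n\alpha)\otimes_RO$.

We claim that the grading and the action of the $E^{(j)}$ on
$$Y=(M(x)\otimes_RO)/Af^n\xi=A'\otimes\big(O[f]\xi/f^nO[f]\xi\big)$$
extend to an integrable action of $U_O(\mathfrak{sl}_2)$. By \eqref{comm}, $E$ acts as $\partial'\otimes K^{-1}+1\otimes E$. This is one of the standard coproducts on $U_O(\mathfrak{sl}_2)$, so it is enough to treat the two factors.

For the second factor, $f^j=(q_i-q_i^{-1})^j[j]!\,F^{(j)}$, and the scalar is a unit when $j<n\leq\ell_\alpha$. So this factor is the Weyl module of highest weight $n-1$. The first factor is the graded dual of the image $Y'$ of $U_O^+$ in $U^+_\bK/EU_\bK^+$, and $\partial'$ is the transpose of right multiplication by $E$. Now $U_\bK^+/EU_\bK^+$ is a right parabolic Verma module: it is generated by a vector of weight $0$ which is killed by $E$ and by all the $F_j$. It is integrable for the $i$th copy of $\mathfrak{sl}_2$, and $Y'$ is its Lusztig lattice. This proves the claim.

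Put $n'=n-\langle\beta,\alpha^\vee\rangle$ and $j=\max(n',0)$, so that $j<n$. The vector $a\xi$ is the image of the highest weight vector of $M(x-\beta)\otimes\bC$, and $\langle x-\beta,\alpha^\vee\rangle=n'$. Hence $f^ja\xi$ is singular. Its weight takes the negative value $-|n'|-1$ on $\alpha^\vee$. By the claim and \eqref{dominant}, it maps to zero in $Y\otimes\bC$. Therefore
$$f^ja=a'f^n,$$
where $a'$ is a nonzero singular vector of $M(x-n\alpha)\otimes\bC$, of degree $\beta-(n-j)\alpha$. By induction $\psi(a')\neq0$, and \eqref{mult} gives $\psi(a)\neq0$.
\end{proof}

Let $C_\beta(x)$ be the quotient of $U^+_{O,\beta}\otimes R$ by the relations $u'u=\tau(\gamma)uu'$ of Lemma \ref{trace}. By Proposition \ref{key} and Nakayama's lemma, $C_\beta(x)$ is generated by $E_\beta$. So $C_\beta(x)\cong R/I_\beta(x)$ for an ideal $I_\beta(x)$, and $\psi$ gives an isomorphism
\begin{equation}\label{hom}
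\Hom(M(x-\beta),M(x)\otimes D)\cong\{\delta\in D\,|\,I_\beta(x)\delta=0\}.
\end{equation}

\begin{cor}\label{faithful}
Let $N\in\sM$ and $N'\in\sM^\fl$, and let $D$ be an $R$-module. Then $\bV$ is injective on $\Hom(N,N'\otimes D)$.
\end{cor}

\begin{proof}
A flag of $N'$ splits over $R\otimes_OA$, so we may assume that $N'=M(x)$. The image of a nonzero morphism contains a nonzero singular vector $a$. The class of $a$ in $\bV(M(x)\otimes D)=D$ is a unit times $\psi(a)$, which is nonzero by \eqref{hom}.
\end{proof}

\begin{prop}\label{linkage}
Let $\beta\neq0$. If $x-\beta=s_Hx$ for a hyperplane $H$, then $I_\beta(x)=(h_H)$. Otherwise, $I_\beta(x)$ is contained in no prime of height at most one.
\end{prop}

\begin{proof}
Taking $u'=1$ shows that $1-\tau(\beta)\in I_\beta(x)$. This element is either a unit, or a unit times the linear form
$$g_\beta=2v_\beta+(\beta,2x-\beta)\hbar .$$
Thus $I_\beta(x)\neq0$, and the only height one prime which can contain it is $(g_\beta)$. That prime does not contain $\hbar$.

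Let $\fq$ be a height one prime with $\hbar\notin\fq$. Over its residue field $q$ is transcendental, and $M(x)$ becomes an ordinary quantum Verma module. By the Shapovalov determinant formula \cite[Prop. 1.9]{DK}, this module is reducible if and only if, for some $\alpha\in\Phi^+$ and some $j\geq1$,
$$q^{2d_\alpha n}e^{2v_\alpha}\equiv1\pmod\fq,\qquad\text{where } n=\langle x,\alpha^\vee\rangle-j.$$
This says that $n\in\ell_\alpha\bZ$ and $\fq=(h_H)$, where $H=H_{\alpha,n}$. In that case $s_Hx=x-j\alpha$.

Suppose that $I_\beta(x)\subseteq\fq$. By \eqref{hom} the module is reducible, so $g_\beta$ is proportional to some $h_H$ as above. Comparing coefficients gives $\beta=j\alpha$, that is, $x-\beta=s_Hx$.

Conversely, let $x-\beta=s_Hx$ and $\fq=(h_H)$. The module is reducible, so $I_{\beta'}(x)\subseteq\fq$ for some $\beta'\neq0$. The previous paragraph forces $\beta'=\beta$. Then $g_\beta\in I_\beta(x)\subseteq(h_H)$, and $g_\beta$ is a nonzero scalar multiple of $h_H$.
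\end{proof}

In particular, the Verma modules $M(x)\otimes\bF$ are irreducible, and hence self-dual. So $N\otimes\bF$ is a direct sum of Verma modules for every $N\in\sM^\fl$.

\section{Lattices and Verma flags}

Let $\fq$ be a height one prime of $R$. The \emph{$\fq$-classes} in $X$ are the sets $\{x,s_Hx\}$ if $\fq=(h_H)$, and the singletons if $\fq$ is not of this form. A \emph{lattice} is a free $R$-module $B$ of finite rank, together with a decomposition $B\otimes\bF=\bigoplus_{x\in X}B^x$. We require that the projections $e_x$ satisfy, for every $\fq$:
\begin{enumerate}
\item[(L1)] the sum of the $e_x$ over a $\fq$-class preserves $B_\fq$;
\item[(L2)] if $\fq=(h_H)$, then each $h_He_x$ preserves $B_\fq$.
\end{enumerate}
Morphisms are $R$-linear maps respecting the decompositions. Let $\sL$ be the category of lattices. Put $B_{\geq x}=B\cap\bigoplus_{\hgt y\geq\hgt x}B^y$, and define $B_{>x}$ similarly. Let $\sL^\fl$ consist of the lattices whose \emph{layers} $B_{\geq x}/B_{>x}$ are all free.

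For $N\in\sM^\fl$, the isotypic decomposition of $N\otimes\bF$ induces a decomposition of $\bV N\otimes\bF$.

\begin{thm}\label{lattices}
The functor $\bV$ is an equivalence $\sM^\fl\to\sL^\fl$. A morphism in $\sM^\fl$ is surjective if and only if its image under $\bV$ is surjective on every layer.
\end{thm}

\begin{proof}
\underline{Step 1: $\bV N\in\sL^\fl$.} Let $N_{\geq x}$ be the submodule generated by the weight spaces $N_\mu$ with $\hgt(\mu+\rho)\geq\hgt x$. It is a term of an ordered Verma flag, and $\bV(N_{\geq x})=(\bV N)_{\geq x}$. So the layers are free. This description of $N_{\geq x}$ also proves the assertion about surjections.

For $x\neq y$, an extension of $M(y)_\fq$ by $M(x)_\fq$ splits uniquely over $\bF$. Hence the $\Ext^1$-group over $R_\fq$ is $\Hom(M(y),M(x)\otimes\bF/R_\fq)$. By \eqref{hom} and Proposition \ref{linkage}, it vanishes unless $\fq=(h_H)$ and $y=s_Hx<x$, and in that case it is killed by $h_H$. So $N_\fq$ is a direct sum indexed by the $\fq$-classes, and $h_H$ kills the extension class of each summand. This gives (L1) and (L2).

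\smallskip\noindent
\underline{Step 2: $\bV$ is fully faithful.} This is clear over $\bF$. Let $\varphi:N\otimes\bF\to N'\otimes\bF$ be a morphism such that $\bV\varphi$ maps $\bV N$ into $\bV N'$. Then $\bV$ kills the induced morphism $N\to N'\otimes\bF/R$. By Corollary \ref{faithful}, $\varphi(N)\subseteq N'$. The same argument applies with $R_\fq$ in place of $R$.

\smallskip\noindent
\underline{Step 3: $\bV$ is essentially surjective.} Let $0\neq B\in\sL^\fl$, and choose $x$ with $B^x\neq0$ and $\hgt x$ maximal. Put $B_x=B\cap B^x$ and $D=B^x/B_x$. By induction on the rank, $B/B_x=\bV N'$ for some $N'\in\sM^\fl$. The lattice $B$ is the pullback of $B^x\to D$ along an $R$-linear map $\varphi:\bV N'\to D$. Suppose that $\varphi=\bV\widetilde\varphi$ for a morphism $\widetilde\varphi:N'\to M(x)\otimes D$. Then the pullback $N$ of $M(x)\otimes B^x\to M(x)\otimes D$ along $\widetilde\varphi$ is an extension of $N'$ by $M(x)\otimes B_x$, and $\bV N\cong B$. So it suffices to lift $\varphi$.

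We first lift each composite $\varphi_\fq:\bV N'\to D_\fq$. Only finitely many of these are nonzero. If $\varphi_\fq\neq0$, then (L1) shows that $\fq=(h_H)$, that $y=s_Hx$ satisfies $y<x$, and that $\varphi_\fq$ factors through the free $R_\fq$-module $D'=e_y(\bV N')_\fq$. By (L2), $h_H\varphi_\fq=0$. By Step 2, the map $\bV N'\to D'$ lifts to $N'\to M(y)\otimes D'$. By \eqref{hom} and Proposition \ref{linkage}, the map $D'\to D_\fq$ lifts to $M(y)\otimes D'\to M(x)\otimes D_\fq$. The composite of these two morphisms lifts $\varphi_\fq$.

Together the lifts give a morphism $N'\to M(x)\otimes\bigoplus_\fq D_\fq$. Since $R$ is normal, $D$ embeds in $\bigoplus_\fq D_\fq$. The induced morphism $N'\to M(x)\otimes\big((\bigoplus_\fq D_\fq)/D\big)$ is killed by $\bV$, so it is zero by Corollary \ref{faithful}. Thus the lift takes values in $M(x)\otimes D$, as required.
\end{proof}

The functor on $\sM_{\leq n}$ given by a weight space is represented by a module induced from a finite truncation of $U_O^+\otimes R$. This module has a finite Verma flag. Hence $\sM_{\leq n}$ is the category of modules over the additive category $\mathcal P_n$ of its projective objects which lie in $\sM^\fl$.

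For a linkage class $\Omega$, the projection $\sum_{x\in\Omega}e_x$ preserves every $B_\fq$, and hence preserves $B$. By Theorem \ref{lattices}, $\mathcal P_n$ decomposes accordingly. Therefore
$$\sM=\bigoplus_\Omega\sM[\Omega],\qquad\text{with } M(x)\in\sM[W_\zeta x].$$
By Lemma \ref{recognize}(a), this restricts to decompositions of $\sC_O$ and $\sC_\zeta$, and $\sC_\zeta\cap\sM[\Omega]=\sC_\zeta[\Omega]$.

\section{Changing the root of unity}

Let $m$ be a positive integer, and let $\zeta'$ be a root of unity with $\ell'_\alpha=m\ell_\alpha$ for all $\alpha$. For example, if $m$ is prime to $6$, we may take any $\zeta'$ whose order is $m$ times that of $\zeta$. Objects attached to $\zeta'$ are marked with a prime.

\begin{thm}\label{dilation}
For each linkage class $\Omega$, there is an equivalence of highest weight categories $\sC_\zeta[\Omega]\to\sC_{\zeta'}[m\Omega]$ which sends $\nabla(x)$ to $\nabla'(mx)$.
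\end{thm}

\begin{proof}
Identify $R$ with $R'$ by $v_i=v_i'$ and $\hbar=m\hbar'$. Multiplication by $m$ takes the hyperplanes for $\zeta$ onto the hyperplanes for $\zeta'$. It satisfies $h'_{mH}=h_H$, and it preserves the order given by $\hgt$. So lattices for $\zeta$ supported on $\Omega$ are the same as lattices for $\zeta'$ supported on $m\Omega$. By Theorem \ref{lattices}, we obtain an $R$-linear equivalence
$$G:\sM^\fl[\Omega]\to\sM'^\fl[m\Omega],\qquad GM(x)\cong M'(mx),$$
which preserves and reflects surjections.

A module in $\sM^\fl\cap\sM_{\leq n}[\Omega]$ is projective in $\sM_{\leq n}$ if and only if every surjection onto it from another such module splits. Hence $G$ identifies $\mathcal P_n[\Omega]$ with $\mathcal P'_{mn}[m\Omega]$. Passing to module categories gives $\sM_{\leq n}[\Omega]\cong\sM'_{\leq mn}[m\Omega]$. By Yoneda's lemma, this equivalence agrees with $G$ on modules with Verma flags. The equivalences are therefore compatible as $n$ grows. They define an $R$-linear equivalence $G:\sM[\Omega]\to\sM'[m\Omega]$.

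The functor $G$ commutes with $\otimes_RD$ and identifies $\sM_O[\Omega]$ with $\sM_O'[m\Omega]$. Also, $x\in X^{++}$ if and only if $mx\in X^{++}$. Thus $G\nabla_O(x)\cong\nabla_O'(mx)$, by Lemma \ref{recognize}(c). By Lemma \ref{recognize}(b), $G$ takes $U_O$-modules with a $\nabla_O$-filtration to $U'_O$-modules. In particular, it takes the tilting modules of $\sC_\zeta[\Omega]$ into $\sC_{\zeta'}$. Every object of $\sC_\zeta[\Omega]$ is a cohomology module of a complex of tilting modules. So Lemma \ref{recognize}(a) shows that $G$ maps $\sC_\zeta[\Omega]$ into $\sC_{\zeta'}[m\Omega]$. The same argument applies to $G^{-1}$.
\end{proof}

\section{Translation functors}

In this section we assume that $\zeta$ is \emph{large}. By this we mean that $\rho\in C$, and that for each $s\in S$ there is a point $c_s\in\overline C\cap X$ with stabilizer $\{1,s\}$. In Theorem \ref{dilation}, $\zeta'$ is large for all sufficiently large $m$.

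Let $c\in\overline C\cap X$, and let $\nu$ be the dominant $W$-conjugate of $c-\rho$. Let $V_c$ be the indecomposable tilting $U_O$-module of highest weight $\nu$. Tensoring with $V_c$, respectively its dual, and then projecting, gives biadjoint exact functors
$$\vartheta_c:\sM[W_\zeta\rho]\to\sM[W_\zeta c],\qquad \vartheta^c:\sM[W_\zeta c]\to\sM[W_\zeta\rho].$$
They preserve Verma flags, and they preserve tilting modules in $\sC_O$. The point $wc$ is the unique point of $W_\zeta c$ nearest to $w\rho$, and the weights of $V_c$ have norm at most $|c-\rho|$. Hence $\vartheta_cM(w\rho)\cong M(wc)$. For the same reason, $\Theta_s=\vartheta^{c_s}\vartheta_{c_s}$ takes $M(w\rho)$ to a module with sections $M(w\rho)$ and $M(ws\rho)$.

If $B$ is a lattice supported on $W_\zeta\rho$, let $\pi_cB$ be the same $R$-module with the decomposition $(\pi_cB)^y=\bigoplus_{wc=y}B^{w\rho}$.

\begin{prop}\label{translation}
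(a) There is an isomorphism of functors $\bV\vartheta_c\cong\pi_c\bV$ on $\sM^\fl[W_\zeta\rho]$.

(b) Let $N\in\sM^\fl[W_\zeta c]$. Then $\Hom(\bV\vartheta^cN,B)\cong\Hom(\bV N,\pi_cB)$, naturally in the lattice $B\in\sL$ supported on $W_\zeta\rho$.
\end{prop}

\begin{proof}
(a) Projection onto the highest weight space of $V_c$ gives a homogeneous $A$-linear map $\vartheta_cN\subseteq V_c\otimes N\to N$. This induces a natural transformation $\eta:\bV\vartheta_c\to\bV$ on $\sM[W_\zeta\rho]$. If $wc-w\rho=\nu$, then $\vartheta_cM(w\rho)$ is generated by the tensor product of the two highest weight vectors. So $\eta$ is bijective on $M(w\rho)$. This condition on $w$ involves only its linear part.

Suppose that $y=s_Hx<x$, and that $\eta$ is bijective on $M(y)$. By Proposition \ref{linkage}, there is a morphism $\sigma:M(y)\to M(x)/h_HM(x)$ such that $\bV\sigma$ is surjective. By naturality, $\eta$ is surjective on $M(x)/h_HM(x)$. By Nakayama's lemma, it is bijective on $M(x)$. Now, given $x=w\rho$ and $\alpha\in\Phi^+$, we have $s_Hx<x$ for $H=H_{\alpha,n}$ with $n\ll0$. This step multiplies the linear part of $w$ by $s_\alpha$. So from any $x$ we can descend to a point with any prescribed linear part. Hence $\eta$ is bijective on all Verma modules, and so on $\sM^\fl[W_\zeta\rho]$. Naturality over $\bF$ shows that $\eta$ respects the decompositions.

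(b) The unit of adjunction and (a) give a natural map from left to right. By Theorem \ref{lattices}, it is bijective when $B\in\sL^\fl$. Let $B$ be arbitrary. By (L1), (L2) and the theory of elementary divisors, $B_\fq$ is a direct sum of localizations of lattices of two kinds: lattices of rank one, and lattices $\{(a,a')\in R^2\,|\,a\equiv a'\bmod h_H\}$ supported on $\{x,s_Hx\}$. Both kinds lie in $\sL^\fl$. So the map is bijective after localizing at each $\fq$. Both sides are the intersections of these localizations, and (b) follows.
\end{proof}

Fix a linkage class $\Omega=W_\zeta b$. For a sequence $\bs=(s_1,\dots,s_k)$ in $S$, put
$$N(\bs)=\vartheta_b\Theta_{s_k}\cdots\Theta_{s_1}M(\rho),\qquad T_O(\bs)=\vartheta_b\Theta_{s_k}\cdots\Theta_{s_1}O,$$
where $O$ denotes the trivial module. Then $T(\bs)=T_O(\bs)\otimes\bC$ is a tilting module. Tensoring and projection act by the same formulas on the Verma characters and on the Weyl characters $\chi(x)$, $x\in X$. Hence
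\begin{equation}\label{nx}
(T(\bs):\Delta(x))=n_x(\bs):=\sum_{w\in W}\sgn(w)\,(N(\bs):M(wx))\qquad(x\in\Omega^+).
\end{equation}
In particular, $T(\bs)=0$ if $s_1\in W$, since then $\vartheta_{c_{s_1}}O=0$.

\begin{lem}\label{full}
There is a full $R$-linear functor on the modules $N(\bs)$ which sends $N(\bs)$ to $T_O(\bs)$.
\end{lem}

\begin{proof}
For $N\in\sM^\fl$, let $\Int N$ be the image of $N$ in the largest finite dimensional quotient of $N\otimes_R\bK$. The functor $\Int$ commutes with the projections onto linkage classes. By adjunction, it commutes with tensoring by $O$-free objects of $\sC_O$. Also $\Int M(\rho)=O$. Hence $\Int N(\bs)=T_O(\bs)$.

If $V,V'\in\sC_O$ are $O$-free, then $\Int$ maps $\Hom(V\otimes M(\rho),V'\otimes M(\rho))$ onto $\Hom(V,V')$, because $\Int(\varphi\otimes1)=\varphi$. Surjectivity passes to direct summands, and each $N(\bs)$ is a summand of some $V\otimes M(\rho)$.
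\end{proof}

We now recall the results of Fiebig \cite[\S\S2--3]{F1} on $\sO^+_J$. This block has a deformation over the local ring at $0$ of the symmetric algebra of the Cartan subalgebra of $\fa$. Identify the completion of that ring with $R$, in such a way that the coroot of $s_H$ becomes a multiple of $h_H$. (This is where $v_0$ is needed.) Fiebig proves the following.
\begin{enumerate}
\item[(F1)] Projective modules deform, and $\Hom$ between them commutes with base change.
\item[(F2)] There are translation functors onto and out of the walls. They preserve projectives, and act on Verma multiplicities as $\vartheta_c$ and $\vartheta^c$ do.
\item[(F3)] The center of the deformed block is the algebra $Z_\Omega$ of families $(z_x)_{x\in\Omega}$ with $z_x\equiv z_{s_Hx}\bmod h_H$. There is a fully faithful exact functor from modules with a Verma flag to $Z_\Omega$-modules. It takes Verma modules to the evident modules of rank one, and it takes the translation functors to restriction and induction.
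\end{enumerate}
After completion, the functor in (F3) takes values in $\sL$, by the description of the subgeneric blocks in \cite[\S3.1]{F1}. Lattices supported on $\Omega$ are $Z_\Omega$-modules, with the same morphisms. So restriction is $\pi_c$, and induction has the universal property in Proposition \ref{translation}(b).

Let $P(\bs)\in\sO_J^+$ be the projective module obtained from the dominant regular Verma module by the same translations as $N(\bs)$. By Proposition \ref{translation} and induction on $k$, the deformation of $P(\bs)$ has the same lattice as $N(\bs)$. Therefore
\begin{equation}\label{compare}
\Hom(P(\bs),P(\bs'))\cong\Hom(N(\bs),N(\bs'))\otimes_R\bC,
\end{equation}
compatibly with composition. For $x\in\Omega$, let $P(x)\in\sO_J^+$ be the indecomposable projective labeled by $x$. For a projective $P$, let $P^\fp$ be its largest $\fp$-integrable quotient. The $P^\fp(x)$, $x\in\Omega^+$, are the indecomposable projectives of the $\fp$-parabolic subcategory.

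\begin{prop}\label{tilt}
The additive category generated by the $P^\fp(x)$, $x\in\Omega^+$, is equivalent to the category of tilting modules in $\sC_\zeta[\Omega]$. The equivalence sends $P^\fp(x)$ to $T(x)$.
\end{prop}

\begin{proof}
By \eqref{compare} and Lemma \ref{full}, there is a full functor $\Psi$ with $\Psi P(\bs)=T(\bs)$. Extend it to direct sums and summands. If $\bs$ is a reduced word for $w$, then $P(wb)$ is a summand of $P(\bs)$. So $\Psi$ is defined on all finitely generated projectives.

Let $z\in\Omega\setminus\Omega^+$. Then $z$ lies in the closure of an alcove $wC$ on the negative side of some $H_{\alpha_i,0}$. So $z=wb$, and $w$ has a reduced word starting in $W$. Hence $\Psi P(z)=0$. Now $\Hom(P^\fp,P'^\fp)$ is the quotient of $\Hom(P,P')$ by the maps which factor through sums of such $P(z)$. Thus $\Psi$ induces a full functor on the modules $P^\fp$.

By BGG reciprocity and the character formula for parabolic Verma modules, the parabolic Verma multiplicities of $P^\fp(\bs)$ are the numbers $n_x(\bs)$ of \eqref{nx}. Hence
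$$\dim\Hom(P^\fp(\bs),P^\fp(\bs'))=\sum_{x\in\Omega^+}n_x(\bs)n_x(\bs')=\dim\Hom(T(\bs),T(\bs')).$$
So the induced functor is fully faithful.

It remains to match the labels. A reflection which moves a point away from $C$ does not decrease its norm, and it increases the norm unless the reflection lies in $W$. So the Bruhat order on $\Omega^+$ is refined by the order by norm. Let $\bs$ be a reduced word for the shortest $w$ with $wb=x\in\Omega^+$. Then $n_x(\bs)=1$, and every other $y$ with $n_y(\bs)\neq0$ has $|y|<|x|$. Thus $P^\fp(\bs)$ is the sum of $P^\fp(x)$ and modules $P^\fp(y)$ with $|y|<|x|$, and likewise for $T(\bs)$. By induction on $|x|$, we get $\Psi P^\fp(x)\cong T(x)$.
\end{proof}

\section{Category equivalences and the radical series}

From now on $\fg$ and $\zeta$ are arbitrary.

\begin{thm}\label{equiv}
For every linkage class $\Omega$, there is an equivalence of highest weight categories $\sC_\zeta[\Omega]\cong\sO^\fp_J$. It sends $\Delta(x)$ to the parabolic Verma module of highest weight $w_x\cdot\lambda_J^-$.
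\end{thm}

\begin{proof}
Multiplication by $m$ does not change $(W_\zeta,S)$, $J$ or the $w_x$. So, by Theorem \ref{dilation}, we may assume that $\zeta$ is large.

Soergel \cite{So} constructs a contravariant equivalence between categories of modules with parabolic Verma flags, at positive and at negative level. It sends $P^\fp(x)$ to the indecomposable tilting module of $\sO_J^\fp$ labeled by $x$. Compose it with the duality on $\sO_J^\fp$ and with Proposition \ref{tilt}. We obtain an equivalence, preserving labels, between the tilting modules of $\sC_\zeta[\Omega]$ and those of $\sO_J^\fp$.

Both categories are highest weight categories for the order by norm on $\Omega^+$, in which each element has finitely many predecessors. Such a category is determined by its labeled tilting modules. Indeed, its bounded derived category is their bounded homotopy category. The objects $\Delta(x)$ and $\nabla(x)$ are the projections of $T(x)$ onto the left and right orthogonals of the $T(y)$ with $|y|<|x|$. These objects determine the $t$-structure.
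\end{proof}

\begin{cor}\label{KLcor}
Let $\kappa$ be any negative rational number, and put $\zeta=\exp(\pi i/d\kappa)$. The Kazhdan--Lusztig category of $\fg$ at level $\kappa-h^\vee$ is equivalent to $\sC_\zeta$ as a highest weight category. Weyl modules with the same highest weight correspond.
\end{cor}

\begin{proof}
The Kazhdan--Lusztig category is a direct sum of parabolic blocks for the affinization of $\fg$; see \cite[\S\S3--5]{PS}. The real root $\alpha+n\delta$ is integral for these blocks when $n\kappa d/d_\alpha\in\bZ$. Since $\bZ\cap(\kappa d/d_\alpha)\bZ=\ell_\alpha\bZ$, the integral Weyl group acts on $X$ as $W_\zeta$. Its simple reflections are those in the walls of $w_0C$. By \cite[Thm. 11]{F1}, a block of category $\sO$ at negative level depends, together with its labels, only on the integral Coxeter system and the stabilizer of the antidominant weight. So the summand labeled by $\Omega^+$ is equivalent to $\sO_J^\fp$. Now apply Theorem \ref{equiv}.
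\end{proof}

We use the following form of \cite[Thm. 3.12]{SVV}. The truncation of $\sO_J^\fp$ to the ideal generated by one label is the module category of a standard Koszul algebra. Its Koszul dual is a truncation of the positive level block of parabolic type $J$ and singular type $W$, in which $x$ corresponds to $w_x^{-1}$.

\begin{thm}\label{main}
Let $\fg$ be any simple Lie algebra, $\zeta$ any root of unity, and $\Omega$ any linkage class. Let $x,y\in\Omega^+$.

(a) For each finite ideal $\Gamma\subset\Omega^+$, the $U_\zeta$-modules with composition factors labeled by $\Gamma$ form the module category of a standard Koszul algebra.

(b) We have
$$\sum_n\dim\Ext^n(\Delta(y),L(x))\,t^n=t^{l(w_x)-l(w_y)}\sum_{u\in W_J}(-1)^{l(u)}\overline P_{w_yu,w_x}.$$

(c) The multiplicity $[\rad^i\Delta(x)/\rad^{i+1}\Delta(x):L(y)]$ is the coefficient of $t^{l(w_x)-l(w_y)-i}$ in $Q_{w_y,w_x}$.
\end{thm}

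\begin{proof}
Part (a) follows from Theorem \ref{equiv} and \cite{SVV}, since standard Koszulity passes to smaller ideals.

The formula in (b) is that of Ko \cite[(1.0.3)]{Ko}, who proves it when the Kazhdan--Lusztig functor is an equivalence. We recall why it holds in $\sO_J^\fp$. For $J=\emptyset$ it is the homological form of the theorem of Kashiwara and Tanisaki \cite{KT1}. In general, by \cite{ADL}, the left side is the graded multiplicity of the irreducible module $w_x^{-1}$ in the standard module $w_y^{-1}$ of the Koszul dual. That standard module is a $J$-parabolic Verma module. Its graded multiplicities describe its radical series. So, taking a $W_J$-stable truncation, they can be computed in the non-parabolic block, which is the Koszul dual for $J=\emptyset$. There the module has a BGG resolution, with the Verma module $(w_yu)^{-1}$ in homological degree $l(u)$, for $u\in W_J$. By the case $J=\emptyset$, each component of the differential is homogeneous of degree one. The graded Euler characteristic gives (b).

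For (c), note that a Koszul algebra is generated in degree one over its semisimple part, and that $\Delta(x)$ has irreducible head. So the radical series of $\Delta(x)$ is its grading filtration \cite[Prop. 2.4.1]{BGS}. For $y,w\in\sW$ put
$$a_{y,w}=(-t)^{l(w)-l(y)}\overline P_{y,w},\qquad d_{y,w}=t^{l(w)-l(y)}\overline Q_{y,w}.$$
These are mutually inverse matrices. By (a), (b) and duality, in the graded Grothendieck group we have
\begin{equation}\label{graded}
[L(x)]=\sum_{y\in\Omega^+}\Big(\sum_{u\in W_J}t^{l(u)}a_{w_yu,w_x}\Big)[\Delta(y)].
\end{equation}
We must show that the matrix in \eqref{graded} has inverse $(d_{w_z,w_y})_{z,y\in\Omega^+}$.

Fix $s\in J$, and let $(\varepsilon_y)_{y\in\sW}$ be the standard basis of column vectors. If $ws<w$, then $P_{y,w}=P_{ys,w}$. So the $w$th column of $a$ lies in the span of the vectors
$$\varepsilon_{ys}-t\varepsilon_y\quad(y\in\sW,\ y<ys),\qquad \varepsilon_y\quad(y\in\sW,\ ys\notin\sW).$$
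By unitriangularity, the columns with $ws<w$ span the same module as these vectors. For $z\in\Omega^+$ we have $w_zs>w_z$, so the $w_z$th row of $d$ kills all of them. The cosets of $W_J$ contained in $\sW$ are exactly the $w_yW_J$, $y\in\Omega^+$. It follows that $d_{w_z,w_yu}=t^{l(u)}d_{w_z,w_y}$ for $u\in W_J$, and that $d_{w_z,w}=0$ for $w$ outside these cosets. Hence
$$\sum_{y\in\Omega^+}d_{w_z,w_y}\sum_{u\in W_J}t^{l(u)}a_{w_yu,w_x}=\sum_{w\in\sW}d_{w_z,w}\,a_{w,w_x}=\delta_{z,x}.\qedhere$$
\end{proof}

A series with semisimple sections contains the radical series term by term. The series of \cite[Thm. 7.5]{PS} has the multiplicities in (c), so it is the radical series.

\section{Applications}

\subsection{Character formulas} The next formulas are those of Lusztig and of Soergel \cite{So}. They now hold with no condition on the order of $\zeta$. For $x\in\Omega^+$, let $\widetilde w_x$ be the longest element with $\widetilde w_xb=x$.

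\begin{cor}
For every $\fg$, every $\zeta$, and all $x,y\in\Omega^+$,
$$\ch L(x)=\sum_{z\in\Omega^+}\sum_{u\in W_J}(-1)^{l(w_x)-l(w_zu)}P_{w_zu,w_x}(1)\,\chi(z),$$
$$(T(x):\Delta(y))=\sum_{w\in W}\sgn(w)\,P_{w\widetilde w_y,\widetilde w_x}(1).$$
\end{cor}

\begin{proof}
The first formula is \eqref{graded} at $t=1$. By Theorem \ref{equiv} and \cite{So}, $(T(x):\Delta(y))$ is the multiplicity of the parabolic Verma module $y$ in $P^\fp(x)$. By reciprocity, this is the alternating sum over $w\in W$ of the multiplicities of the irreducible module $x$ in the Verma modules $wy$ of $\sO_J^+$. By \cite{KT2}, those multiplicities are $P_{w\widetilde w_y,\widetilde w_x}(1)$.
\end{proof}

\subsection{Open questions} Two related problems are not settled here.

\begin{ques}
Can the equivalence of Corollary \ref{KLcor} be chosen to be braided monoidal at every negative rational level?
\end{ques}

\begin{ques}
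Is the radical series of $\Delta(x)$ always its Jantzen filtration? The multiplicities in the Jantzen filtration were computed in type $A$ by Shan \cite{Sh}.
\end{ques}

\end{document}
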